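\documentclass[a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
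\DeclareMathOperator{\Op}{Op}
\allowdisplaybreaks

\title{On the generating function of free fermions in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Pearcey process and other classical point processes on the line, the generating function of the counting statistics is asymptotically a Gaussian factor times one pair of Barnes $G$-functions per endpoint. We prove such a formula in every dimension $d$, for the ground state of free fermions in a smooth trap or in free space. The number of endpoints is replaced by an explicit boundary integral of order $\hbar^{1-d}$. This establishes the predictions of Smith, Le Doussal, Majumdar and Schehr for the higher cumulants and the von Neumann entanglement entropy, without rotational symmetry, provided that the energy levels do not cluster at the Fermi energy. It also yields Widom's trace formula for Schr\"odinger operators, and the term following the logarithmic one in the Widom--Sobolev formula when one of the two domains is convex.
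\end{abstract}

\noindent{\small{\sc AMS Subject Classification (2020)}: 60G55, 47B35, 81Q20, 41A60.}

\noindent{\small{\sc Keywords}: Determinantal point processes, Generating function asymptotics, Widom conjecture, Entanglement entropy.}

\section{Introduction and statement of results}

The counting statistics of many point processes from random matrix theory obey one asymptotic law. For the Pearcey process, Charlier and Moreillon \cite{CM}, extending \cite{DXZ}, studied the numbers $N_1,\dots,N_m$ of points in $m$ large symmetric intervals. Their asymptotic formula implies that
\begin{equation}\label{pearcey}
\log \E\Big[\prod_{j=1}^m e^{u_jN_j}\Big]=\sum_{j}u_j\E[N_j]+\frac12\sum_{j,k}u_ju_k\Cov(N_j,N_k)+2\sum_j\cG(u_j)+o(1),
\end{equation}
where, with $G$ the Barnes function and $\gamma_{\mathrm E}$ Euler's constant,
\begin{equation}\label{defG}
\cG(u)=\log\Big(G\big(1+\tfrac{u}{2\pi i}\big)G\big(1-\tfrac{u}{2\pi i}\big)\Big)-\frac{1+\gamma_{\mathrm E}}{4\pi^2}u^2 .
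\end{equation}
The factor $2$ counts the endpoints of an interval. The same structure is known for the sine, Airy and tacnode processes \cite{BW,ChSine,ChCl,Xu}. In their discussion of the variance, the authors of \cite{CM} expect much wider universality and refer to the predictions of Smith, Le Doussal, Majumdar and Schehr \cite{SDMS}. These concern free fermions in any dimension, and include conjectures for the higher cumulants and the entanglement entropy of a ball in a radial trap. The Riemann--Hilbert methods behind \eqref{pearcey} are one-dimensional. In this paper we prove the analogue of \eqref{pearcey} in all dimensions by a different method.

\medskip
Let $d\ge1$ and $\hbar>0$. We consider the determinantal point process on $\R^d$ whose kernel is one of the following orthogonal projections $P$ on $L^2(\R^d)$.
\begin{itemize}
\item[(T)] \emph{Trapped fermions.} The potential $V$ is real and smooth, with $V\ge c\langle x\rangle^k-C$ and $|\partial^\alpha V|\le C_\alpha\langle x\rangle^k$ for some $k>0$, where $\langle x\rangle=(1+|x|^2)^{1/2}$. We set $P=\one(-\hbar^2\Delta+V\le\mu)$ and $\Gamma_x=\{\xi:|\xi|^2\le\mu-V(x)\}$.
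\item[(F)] \emph{Fermions in free space.} The set $\Gamma\subset\R^d$ is compact and convex, with non-empty interior and smooth boundary. We set $P=\one_\Gamma(-i\hbar\nabla)$ and $\Gamma_x=\Gamma$. For $d=1$ this is the sine process.
\end{itemize}
Let $\Lambda_1,\dots,\Lambda_m$ be bounded open sets with smooth, pairwise disjoint boundaries. In case (T) we assume that $V<\mu$ on their closures, and $\mu$ may vary with $\hbar$ in a compact set on which this holds. Let $N(\Lambda)$ be the number of points in $\Lambda$. Our object is the generating function
\[
F(\vec u)=\E\Big[\prod_{j=1}^m e^{u_jN(\Lambda_j)}\Big],\qquad \vec u\in\cU:=\Big\{\vec u\in\mathbb C^m:\sum_j|\im u_j|<\pi\Big\}.
\]
It does not vanish on $\cU$, and we take the branch of $\log F$ that is zero at $\vec 0$.

The role of the number of endpoints is played by the \emph{number of channels}
\begin{equation}\label{channels}
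\n(\Lambda)=(2\pi\hbar)^{1-d}\int_{\partial\Lambda}\big|\pi_x\Gamma_x\big|\,dS(x),
\end{equation}
where $\pi_x$ is the orthogonal projection onto the tangent hyperplane at $x$. In case (T), $|\pi_x\Gamma_x|=|B_{d-1}|(\mu-V(x))^{(d-1)/2}$, with $B_{d-1}$ the unit ball of $\R^{d-1}$. For $d=1$, $\n(\Lambda)$ is the number of boundary points.

\medskip
For $m=1$, $F$ is a Fredholm determinant of $T=\one_\Lambda P\one_\Lambda$, and the traces of functions of $T$ have a long history. In free space, Widom \cite{W82} conjectured their asymptotics up to the order $\hbar^{1-d}\log\frac1\hbar$. Sobolev \cite{So} proved the conjecture, and the entropy formula of Gioev and Klich \cite{GK} was then proved to the same order in \cite{LSS}. For traps, Deleporte and Lambert \cite{DL} obtained bounds on the entropy and treated the quadratic test function:
\begin{equation}\label{DLvar}
\Var N(\Lambda)=\Tr(T-T^2)\sim\frac{\n(\Lambda)}{2\pi^2}\log\frac1\hbar\qquad\text{as }\hbar\to0 .
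\end{equation}
The Barnes functions only appear at the next order, $\hbar^{1-d}$. For $d\ge2$ and general domains, we know of no earlier result that reaches this order beyond the first two moments.

\medskip
Our main results are as follows.
\begin{itemize}
\item Theorem \ref{thm:main} is the analogue of \eqref{pearcey} in cases (T) and (F). Theorem \ref{thm:ball} makes every term explicit for a spherical Fermi sea.
\item Theorem \ref{thm:entropy} expresses the entanglement entropy through the variance, up to $o(\hbar^{1-d})$.
\end{itemize}
In case (T), the error involves the number $\cN$ of eigenvalues $E$ of $-\hbar^2\Delta+V$, counted with multiplicity, such that $|E-\mu|\le\hbar|\log\hbar|^{-1/2}$. In case (F) we put $\cN=0$. We write $|\vec u|=\sum_j|u_j|$.

\begin{theorem}\label{thm:main}
As $\hbar\to0$,
\begin{equation}\label{main}
\log F(\vec u)=\sum_{j}u_j\E[N(\Lambda_j)]+\frac12\sum_{j,k}u_ju_k\Cov\big(N(\Lambda_j),N(\Lambda_k)\big)+\sum_j\n(\Lambda_j)\,\cG(u_j)+\cR(\vec u),
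\end{equation}
where, for some $c>0$,
\[
\cR(\vec u)=\begin{cases}\bigO\big((1+|\vec u|)^2\cN+\hbar^{1-d}e^{-|\log\hbar|^{1/5}}\big)&\text{in case {\rm(T)}},\\[2pt] \bigO(\hbar^{1-d+c})&\text{in case {\rm(F)}}.\end{cases}
\]
These bounds are uniform for real $\vec u$ with $|\vec u|\le|\log\hbar|^{1/5}$. They are also uniform on each compact subset of $\cU$, with $c$ depending on the subset.
\end{theorem}

\begin{remark}\label{rem:N}
Suppose that $\mu$ is a regular value of $V$. Then $\cN=\bigO(\hbar^{1-d})$ by the Weyl law with sharp remainder \cite[Chapter 10]{DS}. If the periodic orbits of $|\xi|^2+V$ at energy $\mu$ have Liouville measure zero, then $\cN=o(\hbar^{1-d})$ \cite{PR}. Without this assumption, averaging shows that $\cN=o(\hbar^{1-d})$ for all but a vanishing proportion of the Fermi energies in $[\mu-\hbar,\mu+\hbar]$. For the isotropic harmonic oscillator, placing $\mu$ midway between two levels gives $\cN=0$.
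\end{remark}

\begin{theorem}\label{thm:ball}
In case {\rm(F)}, let $\Gamma$ be the closed unit ball and fix $\vec u\in\R^m$. As $\hbar\to0$,
\[
\log F(\vec u)=\sum_ju_j\mathfrak m_j+\sum_j\frac{u_j^2}{2}\sigma_j^2+\sum_{j<k}u_ju_k\Sigma_{jk}+\sum_j\n(\Lambda_j)\log\Big(G\big(1+\tfrac{u_j}{2\pi i}\big)G\big(1-\tfrac{u_j}{2\pi i}\big)\Big)+o(\hbar^{1-d}),
\]
where $\mathfrak m_j=(2\pi\hbar)^{-d}|B_d||\Lambda_j|$, $\psi$ is the digamma function, and
\begin{align*}
\sigma_j^2&=\frac{\n(\Lambda_j)}{2\pi^2}\bigg(\log\frac2\hbar-\psi\Big(\frac{d+1}2\Big)-1-\gamma_{\mathrm E}+\int_0^\infty\big(\gamma_j(t)-t\one_{t<1}\big)\frac{dt}{t^2}\bigg),\\
\gamma_j(t)&=\frac{1}{|B_{d-1}||\partial\Lambda_j|}\int_{S^{d-1}}\big|\Lambda_j\setminus(\Lambda_j+t\omega)\big|\,d\omega,\\
\Sigma_{jk}&=\frac{\hbar^{1-d}}{(2\pi)^{d+1}}\iint\frac{(\one_{\Lambda_j}(x)-\one_{\Lambda_j}(y))(\one_{\Lambda_k}(x)-\one_{\Lambda_k}(y))}{|x-y|^{d+1}}\,dx\,dy .
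\end{align*}
\end{theorem}

Now let $m=1$ and $\Lambda=\Lambda_1$. The entanglement entropy of $\Lambda$ is $S(\Lambda)=-\Tr[T\log T+(1-T)\log(1-T)]$.

\begin{theorem}\label{thm:entropy}
In both cases, as $\hbar\to0$,
\[
S(\Lambda)=\frac{\pi^2}{3}\Var N(\Lambda)+\mathfrak s\,\n(\Lambda)+\bigO(\cN)+o(\hbar^{1-d}),\qquad \mathfrak s=\int_0^\infty\frac{\cG(u)\,du}{2\sinh^2(u/2)}\approx-0.0154 .
\]
\end{theorem}

The ratio $\pi^2/3$ was predicted in \cite{CMV}. The constant $\mathfrak s$ matches the one-dimensional formula of Jin and Korepin \cite{JK}. Together with \eqref{DLvar}, the theorem gives $S(\Lambda)\sim\frac16\n(\Lambda)\log\frac1\hbar$ in a trap, for every regular value $\mu$.

\paragraph{Applications of Theorem \ref{thm:main}.}
Cauchy's estimates at $\vec u=\vec0$ and the Taylor series of $\log G$ give the following area law.

\begin{corollary}\label{cor:cumulants}
Assume $\cN=o(\hbar^{1-d})$. For $p\ge2$, the cumulant of order $2p$ of $N(\Lambda_j)$ equals
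\[
(-1)^{p+1}\frac{(2p)!\,\zeta(2p-1)}{p\,(2\pi)^{2p}}\,\n(\Lambda_j)+o(\hbar^{1-d}).
\]
All other joint cumulants of order at least $3$ of $N(\Lambda_1),\dots,N(\Lambda_m)$ are $o(\hbar^{1-d})$.
\end{corollary}

For a radial trap and a ball of radius $R$, \eqref{channels} gives $\n=2(k_FR)^{d-1}/(d-1)!$, where $k_F=\sqrt{\mu-V(R)}/\hbar$. This is the setting of the predictions in \cite{SDMS}.

\begin{corollary}\label{cor:widom}
Let $\Phi$ be analytic near $[0,1]$ with $\Phi(0)=0$, and put $W(\Phi)=\int_0^1\frac{\Phi(\lambda)-\lambda\Phi(1)}{\lambda(1-\lambda)}d\lambda$. Then
\[
\Tr\Phi(T)=\Phi(1)\,\E[N(\Lambda)]+W(\Phi)\Var N(\Lambda)-\frac{\n(\Lambda)}{2\pi i}\oint\Phi'(z)\,\cG\big(\log(1-\tfrac1z)\big)dz+\bigO(\cN)+o(\hbar^{1-d}),
\]
where the contour surrounds $[0,1]$ counterclockwise. Moreover, in case {\rm(T)} with $\mu$ a regular value of $V$,
\[
\Tr\Phi(T)=\big(W(\Phi)+o(1)\big)\frac{\n(\Lambda)}{2\pi^2}\log\frac1\hbar
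\]
for every $\Phi$ of the form $\lambda(1-\lambda)$ times a Riemann integrable function.
\end{corollary}

\begin{proof}
We have $\Phi(\lambda)=-\frac1{2\pi i}\oint\Phi'(z)\log(1-\lambda/z)dz$. Also, $\log\det(1-T/z)=\log F(u)$ with $u=\log(1-1/z)$, and $|\im u|<\pi$ on the contour. Insert \eqref{main}. Collapsing the contour onto $[0,1]$ turns $u$ into $\Phi(1)$ and $u^2/2$ into $W(\Phi)$. This proves the first claim. Let $\lambda_i$ be the eigenvalues of $T$. By the first claim for polynomials and \eqref{DLvar}, the probability measures $\sum_i\lambda_i(1-\lambda_i)\delta_{\lambda_i}/\Var N(\Lambda)$ converge in moments to Lebesgue measure on $[0,1]$. The second claim follows.
\end{proof}

\paragraph{Scope of the results.}
In case (F), the Fourier transform exchanges $\Lambda$ and $\Gamma$ and preserves the non-zero spectrum of $T$. The results for $m=1$ therefore also hold for an arbitrary smooth bounded Fermi sea if $\Lambda$ is convex, with $|\pi_x\Gamma|$ replaced by $\frac12\int_{\partial\Gamma}|\nu(x)\cdot\nu(\xi)|\,dS(\xi)$, where $\nu$ denotes the unit normals. We do not treat two non-convex domains. In case (T), the mean and the covariance enter \eqref{main} as exact quantities, and we do not compute their own terms of order $\hbar^{1-d}$.

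\paragraph{Outline.}
We smooth the indicators of the $\Lambda_j$ over a layer whose width is a large number $s$ of wavelengths. Section \ref{sec:diff} gives a differential identity for the non-Gaussian part $\Psi$ of $\log F$, and Section \ref{sec:comm} contains two commutator estimates. In Section \ref{sec:smooth} we show that $\Psi$ is negligible for the smoothed statistic. We split a test function into an energy-raising part and a remainder, as in the operator-theoretic proofs of the strong Szeg\H{o} theorem \cite{W76} and its version for periodic flows \cite{GO}. In Section \ref{sec:boundary} we show that removing the smoothing has a local effect, given by an integral of one-dimensional problems. The reduction of a flat boundary to such problems goes back to \cite{W90}. Section \ref{sec:proofs} evaluates them using \cite{BW} and completes the proofs.

\section{Differential identity}\label{sec:diff}

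Put $L=1/\hbar$ and dilate space by $L$, so that the domains become $L\Lambda_j$. Let $U=1+|\vec u|$. Throughout, $\vec u$ is either real or in a fixed compact subset of $\cU$. The constants $c,C>0$ and those implicit in $\lesssim$ may depend on that subset, but not otherwise on $\vec u$, nor on $L$, which is large. We write $P^\perp=1-P$ and $\|\cdot\|_1$ for the trace norm. The letters $Q,Q'$ denote cubes of the unit lattice.

\subsection{Background from semiclassical analysis}

We first write $P=\one(H\le0)$ with a bounded self-adjoint operator $H=1-M$.

In case (F), take $M=a_0(-i\nabla)$. Here $a_0\in C_c^\infty(\R^d)$ is real, $a_0>1$ in the interior of $\Gamma$, $a_0<1$ outside $\Gamma$, and $\nabla a_0\ne0$ on $\partial\Gamma$. We put $a=a_0$.

In case (T), take $M=\vartheta(-\hbar^2\Delta+V-\mu)$, written in the dilated variable. Here $\vartheta\in C_c^\infty(\R)$ is real, $\vartheta(E)=1-E$ on $[\inf V-\mu,\frac12]$, and $\vartheta\le\frac12$ on $[\frac12,\infty)$. By the semiclassical functional calculus \cite[Theorem 8.7]{DS}, $M$ has Weyl symbol $a=a_0+L^{-1}a_1$, where $a_0=\vartheta(|\xi|^2+V-\mu)$ and $a_1$ is bounded in the Schwartz space.

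In both cases the kernel of $M$ is
\begin{equation}\label{Mkernel}
M(x,y)=(2\pi)^{-d}\int e^{i(x-y)\cdot\xi}\,a\Big(\frac{x+y}{2L},\xi\Big)d\xi .
\end{equation}
It decays rapidly in $x-y$, together with all its derivatives. Hence, for every $n$,
\begin{equation}\label{Mcubes}
\|\one_QM\one_{Q'}\|_1\lesssim\langle\dist(Q,Q')\rangle^{-n}.
\end{equation}
Note also that
\begin{equation}\label{PMb}
P=Mb(H),\qquad b(E)=\frac{\one_{E\le0}}{1-E}.
\end{equation}
In particular, $gP$ is trace class for bounded, compactly supported $g$, and the functions $k_x=P(\cdot,x)$ are bounded in $L^2$.

In case (T), fix a bounded neighborhood $\Omega$ of $\bigcup_j\overline{\Lambda_j}$ with $V<\mu-c$ on $\overline\Omega$. In case (F), let $\Omega=\R^d$. Then
\begin{equation}\label{cluster}
\|\one(|H|\le\delta)\one_Q\|^2\lesssim\delta,\qquad Q\subset L\Omega,
\end{equation}
for $\delta\ge1/L$ in case (T) and for all $\delta>0$ in case (F). For $\delta\ge c$ this is trivial. In case (F) it follows from $|\{|1-a_0|\le\delta\}|\lesssim\delta$. In case (T) we use the standard spectral cluster bound in the classically allowed region, see \cite{KTZ} and \cite[Section 7.4]{Zw}. It states that, in the original variable, the orthonormal eigenfunctions $\psi_k$ satisfy $\sum_{|E_k-E|\le\hbar}|\psi_k(x)|^2\lesssim\hbar^{1-d}$ for $x\in\Omega$ and $E$ near $\mu$. Summing over $\bigO(\delta L)$ energy windows gives \eqref{cluster}.

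\subsection{The non-Gaussian part of the generating function}

Let $f$ be a bounded function such that the oscillation of $\im f$ is at most $\theta_0<\pi$. Then the numerical range of $e^f$ lies in a half-plane away from $0$. So $Pe^fP$ has an inverse $R_f$ on $\Ran P$, and $\|R_f\|\le e^{\|f\|_\infty}/\cos(\theta_0/2)$. If $f$ has compact support, the linear statistic $X_f=\sum_if(x_i)$ satisfies $\E[e^{X_f}]=\det_{\Ran P}(Pe^fP)$ \cite{Sos}. We subtract the first two cumulants and define
\[
\Psi(f)=\log{\det}_{\Ran P}(Pe^fP)-\Tr(fP)-\tfrac12\Tr(PfP^\perp fP).
\]

\begin{proposition}\label{prop:diff}
Let $\phi$ be bounded with compact support. The derivative of $\Psi$ at $f$ in the direction $\phi$ is
\begin{equation}\label{diffid}
\cE(f,\phi):=\Tr\big[(R_fPe^f-Pf)P^\perp\phi P\big]=\int\phi(x)\varrho_f(x)\,dx,
\end{equation}
where
\begin{equation}\label{density}
\varrho_f(x)=e^{f(x)}\langle k_x,R_fk_x\rangle-(1+f(x))\|k_x\|^2+\langle k_x,fk_x\rangle .
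\end{equation}
\end{proposition}

\begin{proof}
The derivative of the log-determinant is $\Tr[R_fPe^f\phi P]=\Tr[P\phi P]+\Tr[R_fPe^fP^\perp\phi P]$. Since $f$ and $\phi$ commute, $\Tr[PfP^\perp\phi P]=\Tr[Pf\phi P]-\Tr[PfP\phi]$ is symmetric in $f$ and $\phi$. This gives the first expression. The second follows by writing each trace as the integral of a kernel over the diagonal.
\end{proof}

Formula \eqref{density} makes sense without compact support, and it does not change when a constant is added to $f$.

Let $g_j$ be smooth, positive in $\Lambda_j$, negative outside $\overline{\Lambda_j}$, equal to the signed distance near $\partial\Lambda_j$, and equal to $-1$ outside a compact set. Put $w_j(x)=Lg_j(x/L)$. Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[1,\infty)$. Define
\[
f_0=\sum_ju_j\one_{L\Lambda_j},\qquad f_s=\sum_ju_j\,\chi(w_j/s),\quad 1\le s\le L^{2/3}.
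\]
Theorem \ref{thm:main} is the statement that $\cR=\Psi(f_0)-\sum_j\n(\Lambda_j)\cG(u_j)$ is small.

\section{Commutator estimates}\label{sec:comm}

\begin{lemma}\label{lem:trace}
{\rm(a)} Let $g$ be bounded and supported in $Z$ cubes at distance $\bigO(L^{2/3})$ from $\bigcup_jL\Lambda_j$. For $1\le t\le L$, and for all $t\ge1$ in case {\rm(F)},
\[
\|e^{-t|H|}gPe^{-t|H|}\|_1\lesssim Z\|g\|_\infty/t .
\]
{\rm(b)} For $s=0$ and for $1\le s\le L^{2/3}$, we have $\|[P,f_s]\|_1\lesssim UL^{d-1}\log L$.
\end{lemma}

\begin{proof}
By \eqref{cluster} and a dyadic decomposition, $\|e^{-t|H|}\one_Q\|^2\lesssim(1+t)^{-1}$ for $Q\subset L\Omega$ and $0\le t\le L$, and for all $t\ge0$ in case (F). For (a), use \eqref{PMb}, insert $\sum_Q\one_Q$ on both sides of $M$, and apply \eqref{Mcubes}. Cubes not contained in $L\Omega$ are at distance at least $cL$ from the support of $g$, so they are negligible.

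For (b), let $g=\chi(w_j/s)$ or $g=\one_{L\Lambda_j}$. Differentiating in $t$ gives
\[
P^\perp gP=e^{-LH}P^\perp gPe^{LH}+\int_0^Le^{-tH}P^\perp[H,g]Pe^{tH}\,dt .
\]
The first term has trace norm $\bigO(L^{d-1})$ by (a). By \eqref{Mcubes},
\[
\|\one_Q[H,g]\one_{Q'}\|_1\lesssim\langle\dist(Q,Q')\rangle^{-n}\osc_{Q\cup Q'}g .
\]
The oscillation is $\lesssim\langle\dist(Q,Q')\rangle/\max(s,1)$. It vanishes unless $Q$ is within $s+C\langle\dist(Q,Q')\rangle$ of $L\partial\Lambda_j$. The sum over all pairs of cubes is thus $\bigO(L^{d-1})$, and pairs not contained in $L\Omega$ are again negligible. So the integrand has trace norm $\lesssim L^{d-1}/(1+t)$. Integrating, and adding the adjoint $PgP^\perp$, proves (b).
\end{proof}

Write $Y(t)=e^{itH}Ye^{-itH}$. We say that a function is \emph{of scale $s$} if it is a linear combination of the $\chi(w_j/s)$ and $(w_j/s)\chi'(w_j/s)$ with coefficients $\bigO(U)$. The next bound is proved by a Gr\"onwall argument of Lieb--Robinson type.

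\begin{lemma}\label{lem:LR}
There is $\lambda_0\ge0$, with $\lambda_0=0$ in case {\rm(F)}, such that for $f,\phi$ of scale $s$ and $t\in\R$,
\[
\|[f,\phi(t)]\|\lesssim U^2\min\{1,\ s^{-2}|t|e^{\lambda_0|t|/L}\}.
\]
\end{lemma}

\begin{proof}
For self-adjoint $B$ we have $\|[e^{iB},Y]\|\le\|[B,Y]\|$. By Fourier expansion, $\|[h(B),Y]\|\le C_h\|[B,Y]\|$ whenever $h'\in C_c^\infty(\R)$. Applying this twice, it suffices to prove
\begin{equation}\label{LR}
\|[w_j(t),w_k]\|\lesssim|t|e^{\lambda_0|t|/L}.
\end{equation}
Let $X=(x/L,-i\nabla)$, with components $X_\alpha$, and put $\omega(t)=\max_\alpha\|[X_\alpha(t),w_k]\|$. Then $\omega(0)\lesssim1$. The Weyl operator with symbol $v$ is $\Op(v)=\int\hat v(\zeta)e^{i\zeta\cdot X}d\zeta$. Hence $\|[\Op(v)(t),w_k]\|\lesssim\omega(t)$ for $v$ in a bounded subset of the Schwartz space.

We have $i[H,X_\alpha]=L^{-1}\Op(v_\alpha)$, where $v_\alpha$ is a first derivative of $a$ up to sign. In case (T) it follows that $\omega(t)\le\omega(0)+CL^{-1}|\int_0^t\omega|$, so $\omega(t)\lesssim e^{\lambda_0|t|/L}$. In case (F), $v_\alpha$ depends only on the conserved momentum, so $\|[\Op(v_\alpha)(t),w_k]\|\lesssim1$ for all $t$.

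The position components of $X$ commute with $w_k$ at $t=0$. Integrating once more, we get $\|[x_\alpha(t)/L,w_k]\|\lesssim L^{-1}|t|e^{\lambda_0|t|/L}$. Since $w_j=Lg_j(x/L)$ with $g_j+1\in C_c^\infty$, Fourier expansion gives \eqref{LR}.
\end{proof}

\section{Asymptotic analysis of the smoothed statistic}\label{sec:smooth}

\subsection{Raising the energy}

Fix an even function $\kappa$ of Gevrey class $2$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Let $\tau\ge1$, and choose $B\in[4\|H\|,8\|H\|]$ such that $B\tau$ is a power of $2$. Define $q$ and $q_0$ by
\[
\int q(t)e^{it\omega}dt=\one_{\omega>0}\big(\kappa(\omega/B)-\kappa(\tau\omega)\big),\qquad \int q_0(t)e^{it\omega}dt=\kappa(\tau\omega).
\]
The first function is a dyadic sum of dilates of one Gevrey bump. Therefore
\[
|q(t)|+|q_0(t)|\lesssim\min\{1,|t|^{-1}\}e^{-c\sqrt{|t|/\tau}},\qquad\|q_0\|_{L^1}\lesssim1 .
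\]
For $\phi$ of scale $s$, put
\[
A=\int q(t)\phi(t)\,dt,\qquad A_0=\int q_0(t)\phi(t)\,dt .
\]
These operations multiply the matrix element of $\phi$ from energy $E$ to energy $E'$ by the above functions of $\omega=E'-E$. With $\Pi=\one(|H|\le1/\tau)$, we thus have
\begin{equation}\label{raising}
PAP^\perp=0,\qquad P^\perp\phi P=P^\perp AP+P^\perp A_0P,\qquad P^\perp A_0P=\Pi P^\perp A_0P\Pi .
\end{equation}
The operators $PA$ and $AP$ are trace class, and $\|A_0\|\lesssim U$. By Lemma \ref{lem:LR}, for $f$ of scale $s$,
\begin{equation}\label{eta}
\|[f,A]\|+\|[f,A_0]\|\lesssim U^2\eta,\qquad \eta:=\int e^{-c\sqrt{|t|/\tau}}\min\{1,s^{-2}|t|e^{\lambda_0|t|/L}\}\frac{dt}{|t|}.
\end{equation}

\begin{proposition}\label{prop:ward}
Let $f=\theta f_s$ with $\theta\in[0,1]$, and let $\phi$ be of scale $s$. Then
\[
\cE(f,\phi)=\cE_0+\bigO\big(e^{CU}\eta L^{d-1}\log L\big),\qquad\cE_0:=\Tr\big[(R_fPe^f-Pf)P^\perp A_0P\big].
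\]
\end{proposition}

\begin{proof}
Write $R=R_f$. By \eqref{raising}, $\cE-\cE_0=\Tr[RPe^fP^\perp AP]-\Tr[PfP^\perp AP]$. Since $PA=PAP$, we have $\Tr[RPAe^fP]=\Tr[PAP]=\Tr[RPe^fPAP]$. Consequently, with $K=A-e^{-f}Ae^f$,
\[
\Tr[RPe^fP^\perp AP]=\Tr\big[RP[e^f,A]P\big]=\Tr[RPe^fKP]=\Tr[PKP]+\Tr[RPe^fP^\perp KP].
\]
In the same way, $\Tr[PfP^\perp AP]=\Tr[P[f,A]P]$. Next,
\[
K=\int_0^1e^{-yf}[f,A]e^{yf}dy,\qquad K-[f,A]=-[f,K'],\qquad K':=\int_0^1(1-y)e^{-yf}[f,A]e^{yf}dy .
\]
As $PfP$ is trace class, $\Tr[PfP,PK'P]=0$. We conclude that
\[
\cE-\cE_0=\Tr[RPe^fP^\perp KP]-\Tr[PfP^\perp K'P]+\Tr[PK'P^\perp fP].
\]
By \eqref{eta}, $\|K\|+\|K'\|\lesssim e^{CU}\eta$. Each term also contains an off-diagonal block of $f$ or $e^f$, whose trace norm is $\lesssim e^{CU}\|[P,f]\|_1$. Lemma \ref{lem:trace}(b) finishes the proof.
\end{proof}

Suppose that $\phi$ is supported in $Z$ cubes, and that $\tau\le L$ in case (T). By \eqref{raising} and Lemma \ref{lem:trace}(a),
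\begin{equation}\label{E0}
|\cE_0|\lesssim e^{CU}\|q_0\|_{L^1}\|\Pi\phi P\Pi\|_1\lesssim e^{CU}Z/\tau .
\end{equation}

\subsection{The smoothed statistic is Gaussian}

From now on we fix
\[
\varepsilon=\frac1{120(d+1)},\qquad r=L^{10\varepsilon}.
\]

\begin{proposition}\label{prop:smooth}
Let $L^{\varepsilon/2}\le s\le L^\varepsilon$. In case {\rm(F)}, $|\Psi(f_s)|\lesssim e^{CU}L^{d-1-c}$. In case {\rm(T)}, if $|\vec u|\le(\log L)^{1/5}$, then
\[
|\Psi(f_s)|\lesssim U^2\cN+L^{d-1}e^{-(\log L)^{1/5}} .
\]
\end{proposition}

\begin{proof}
We first increase the scale from $s$ to $s_1=L^{2/3}$, and then deform $f_{s_1}$ to zero.

\smallskip
\emph{Step 1: increasing the scale.} Let $s\le\sigma\le s_1$. The function $\phi=\sigma\partial_\sigma f_\sigma$ is of scale $\sigma$ and is supported in $\bigO(\sigma L^{d-1})$ cubes. Take $\tau=\sigma^{5/4}\le L^{5/6}$. Splitting the integral in \eqref{eta} at $|t|=L$ gives $\eta\lesssim\sigma^{-3/4}$. Proposition \ref{prop:ward} and \eqref{E0} yield
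\[
|\sigma\partial_\sigma\Psi(f_\sigma)|=|\cE(f_\sigma,\phi)|\lesssim e^{CU}\sigma^{-1/4}L^{d-1}\log L .
\]
Hence $|\Psi(f_s)-\Psi(f_{s_1})|\lesssim e^{CU}L^{d-1-c}$.

\smallskip
\emph{Step 2: case {\rm(F)}.} We have $\Psi(f_{s_1})=\int_0^1\cE(\theta f_{s_1},f_{s_1})d\theta$. Take $\phi=f_{s_1}$ and $\tau=L^{7/6}$. As $\lambda_0=0$, we get $\eta\lesssim\tau/s_1^2=L^{-1/6}$. Also $Z\lesssim L^d$, so \eqref{E0} gives $|\cE_0|\lesssim e^{CU}L^{d-1-1/6}$. This settles case (F).

\smallskip
\emph{Step 3: case {\rm(T)}.} Again take $f=\theta f_{s_1}$ and $\phi=f_{s_1}$, now with $\tau=L(\log L)^{1/2}$. We may assume $\lambda_0\ge1$. Splitting the integral in \eqref{eta} at $|t|=L\log L/(6\lambda_0)$ gives
\[
\eta\lesssim L^{-1/6}\log L+e^{-c(\log L)^{1/4}} .
\]
The error in Proposition \ref{prop:ward} is therefore acceptable, and it remains to show $|\cE_0|\lesssim U^2\cN$.

By \eqref{raising}, $P^\perp A_0P$ has rank at most $\cN$. Thus $|\Tr[PfP^\perp A_0P]|\lesssim U^2\cN$. For the other term of $\cE_0$, we must avoid the factor $\|R_f\|$, which can be exponentially large in $U$. For $|z|\le c_1/U$, with $c_1$ small, define
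\[
\Delta(z)={\det}_{\Ran P}\Big(1+zR_fPe^fP^\perp A_0P(1+zPA_0P)^{-1}\Big)=\frac{\det\big(Pe^f(1+zA_0)P\big)}{\det(Pe^fP)\det(1+zPA_0P)} .
\]
Then $\Delta(0)=1$ and $\Delta'(0)=\Tr[R_fPe^fP^\perp A_0P]$. The rank bound gives $\log|\Delta(z)|\le CU\cN$. Moreover,
\[
e^f(1+zA_0)=e^{\re f/2}\,e^{i\im f}(1+z\widetilde A_0)\,e^{\re f/2},\qquad\widetilde A_0=e^{\re f/2}A_0e^{-\re f/2}.
\]
By \eqref{eta} applied to $\re f$, we have $\|\widetilde A_0\|\lesssim U+e^{CU}\eta\lesssim U$. For small $c_1$, the numerical range of $e^{i\im f}(1+z\widetilde A_0)$ thus lies in a half-plane away from $0$. So $\Delta$ has no zeros in the disk $|z|\le c_1/U$. The Borel--Carath\'eodory inequality for $\log\Delta$ gives $|\Delta'(0)|\lesssim U^2\cN$.
\end{proof}

\section{Asymptotic analysis near the boundary}\label{sec:boundary}

In this section $\vec u$ is real and $1\le s\le L^\varepsilon$.

\subsection{The one-dimensional model}

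Let $I\subset\R$ be an interval of length $\ell$, let $u\in\R$, and for $\theta\in[0,1]$ put
\begin{equation}\label{model}
h_\theta(y)=u\big((1-\theta)\chi(y/s)+\theta\one_{y>0}\big).
\end{equation}
Let $\varrho^I_\theta$ be the function \eqref{density} for the projection $\one_I(-i\partial_y)$ on $L^2(\R)$ and $f=h_\theta$. Define
\[
D(s\ell,u)=u\int_0^1\int_{-s}^s\big(\one_{y>0}-\chi(y/s)\big)\varrho_\theta^I(y)\,dy\,d\theta .
\]
Translating $I$ and dilating $y$ shows that this depends on $I$ and $s$ only through $s\ell$. Since $\|k_y\|^2=\ell/2\pi$ in this model,
\begin{equation}\label{Dcrude}
|D(\sigma,u)|\lesssim e^{C|u|}\sigma .
\end{equation}

\subsection{Freezing the coefficients}

Fix $x_0\in L\partial\Lambda_j$. Let $H^\flat=1-a_0(x_0/L,-i\nabla)$, and let $P^\flat=\one(H^\flat\le0)=\one_{\Gamma_{x_0/L}}(-i\nabla)$.

\begin{lemma}\label{lem:freeze}
Let $\beta=\one_{(-\infty,0]}$ or $\beta=b$. For every $v\in L^2$,
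\[
\|(\beta(H)-\beta(H^\flat))v\|\lesssim L^{-1/12}\|v\|+\|\one_{|x-x_0|>r}\,v\| .
\]
\end{lemma}

\begin{proof}
We may assume that $v$ is supported in $|x-x_0|\le r$ and that $\|v\|=1$. By \eqref{Mkernel} and the Schur test, $\|(H-H^\flat)\langle x-x_0\rangle^{-1}\|\lesssim1/L$. Since $\nabla_\xi a_0$ is bounded, $\|\langle x-x_0\rangle e^{itH^\flat}v\|\lesssim r+|t|$. Duhamel's formula gives
\[
\|(e^{itH}-e^{itH^\flat})v\|\lesssim L^{-1}|t|(r+|t|).
\]
Let $\delta=L^{-1/3}$. Choose a uniformly bounded $\beta_\delta\in C_c^\infty(\R)$ that agrees with $\beta$ on both spectra outside $[-\delta,\delta]$ and satisfies $\int|t|^n|\hat\beta_\delta(t)|dt\lesssim\delta^{-n}$ for $n=1,2$. Then
\[
\|(\beta_\delta(H)-\beta_\delta(H^\flat))v\|\lesssim L^{-1}(r\delta^{-1}+\delta^{-2}).
\]
Summing \eqref{cluster} over $\bigO(r^d)$ cubes gives $\|\one(|H|\le\delta)v\|\lesssim(\delta r^d)^{1/2}$, and the same holds for $H^\flat$. All these terms are $\bigO(L^{-1/12})$ because $r^{d+1}=L^{1/12}$.
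\end{proof}

\subsection{Removing the smoothing}

For $x\in\partial\Lambda_j$, let $\nu(x)$ be the inner unit normal. For $p\in\pi_x\Gamma_x$, the set $I(x,p)=\{\xi_1\in\R:p+\xi_1\nu(x)\in\Gamma_x\}$ is an interval, by convexity. Denote its length by $\ell(x,p)$.

\begin{proposition}\label{prop:boundary}
We have
\[
\Psi(f_0)-\Psi(f_s)=\Big(\frac L{2\pi}\Big)^{d-1}\sum_j\int_{\partial\Lambda_j}\int_{\pi_x\Gamma_x}D\big(s\ell(x,p),u_j\big)\,dp\,dS(x)+\bigO(e^{CU}L^{d-1-c}).
\]
\end{proposition}

\begin{proof}
Let $f=(1-\theta)f_s+\theta f_0$. By Proposition \ref{prop:diff},
\begin{equation}\label{interp}
\Psi(f_0)-\Psi(f_s)=\int_0^1\int(f_0-f_s)(x)\,\varrho_f(x)\,dx\,d\theta .
\end{equation}
The integrand is supported at the points $x=x_0+y\nu$, where $x_0\in L\partial\Lambda_j$ for some $j$, $\nu=\nu(x_0/L)$ and $|y|\le s$. Fix such a point. The terms of $f$ with index other than $j$ are constant in the ball $|x'-x_0|\le r$. Subtracting this constant does not change $\varrho_f$, so we assume that it is zero.

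Put $f^\flat(x')=h_\theta((x'-x_0)\cdot\nu)$, with $u=u_j$ in \eqref{model}. Then $f^\flat(x)=f(x)$. Let $k^\flat$, $R^\flat$ and $\varrho^\flat$ be the objects $k_x$, $R_f$ and $\varrho_f(x)$ built from $P^\flat$ and $f^\flat$, and let $v=R^\flat k^\flat$. Write $\approx$ for equality up to $\bigO(e^{CU}(s/r)^{1/4})$, in $L^2$ for vectors. Note that $L^{-1/12}\le(s/r)^{1/4}$.

By Lemma \ref{lem:decay} in the appendix, $v$ is $\bigO(e^{CU})$ in $L^2\cap L^\infty$ and $\one_{|x'-x_0|>r}v\approx0$. The case $u=0$ of that lemma gives the same for $k^\flat$. In the ball, $w_j(x')=(x'-x_0)\cdot\nu+\bigO(r^2/L)$. So in the ball $f-f^\flat=\bigO(Ur^2/L)$, except on a set of measure $\bigO(r^{d+1}/L)$. Hence
\[
e^fv\approx e^{f^\flat}v,\qquad fk^\flat\approx f^\flat k^\flat .
\]
By \eqref{PMb}, $k_x=b(H)M(\cdot,x)$. By \eqref{Mkernel}, $M(\cdot,x)$ differs from its frozen version by $\bigO(s/L)$ in $L^2$, and it decays rapidly away from $x$. Lemma \ref{lem:freeze} thus gives $k_x\approx k^\flat$. The same lemma gives $Pv\approx v$ and $Pe^{f^\flat}v\approx P^\flat e^{f^\flat}v$. Therefore
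\[
Pe^fPv\approx Pe^fv\approx Pe^{f^\flat}v\approx P^\flat e^{f^\flat}v=k^\flat\approx k_x .
\]
Applying $R_f$, we get $R_fk_x\approx v$. By \eqref{density}, $\varrho_f(x)\approx\varrho^\flat$.

The Fourier transform in the directions orthogonal to $\nu$ decomposes the flat model into one-dimensional ones. By Plancherel's formula,
\[
\varrho^\flat=(2\pi)^{1-d}\int\varrho_\theta^{I(x_0/L,p)}(y)\,dp .
\]
Finally, insert this in \eqref{interp} and use $dx=(1+\bigO(s/L))\,dS(x_0)\,dy$. The total error is $\lesssim e^{CU}L^{d-1}s(s/r)^{1/4}\le e^{CU}L^{d-1}r^{-1/8}$, because $s\le r^{1/10}$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}

\subsubsection*{The limit of the one-dimensional model}

We claim that for real $u$ and $\sigma>0$,
\begin{equation}\label{Dlimit}
|D(\sigma,u)-\cG(u)|\lesssim e^{C|u|}\min\{1,\sigma^{-c}\}.
\end{equation}
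Apply Propositions \ref{prop:smooth} and \ref{prop:boundary} in case (F) with $d=m=1$, $\Gamma=[-1,1]$ and $\Lambda=(0,1)$. They give
\begin{equation}\label{boot}
\Psi(u\one_{(0,L)})=2D(2s,u)+\bigO(e^{C|u|}L^{-c}),\qquad L^{\varepsilon/2}\le s\le L^\varepsilon .
\end{equation}
The left-hand side does not depend on $s$. Hence $|D(2s',u)-D(2s,u)|\lesssim e^{C|u|}s^{-c}$ for large $s$ and $s\le s'\le s^2$. By iteration, $D(\sigma,u)$ converges as $\sigma\to\infty$, at the rate stated in \eqref{Dlimit}.

To identify the limit we use the theorem of Basor and Widom \cite{BW}, see also \cite{ChSine}. For the process with kernel $\frac{\sin(x-y)}{\pi(x-y)}$ and fixed real $u$, it states that
\[
\log\E[e^{uN((0,L))}]=\frac{uL}{\pi}+\frac{u^2}{2\pi^2}\log(2L)+2\log\Big(G\big(1+\tfrac{u}{2\pi i}\big)G\big(1-\tfrac{u}{2\pi i}\big)\Big)+o(1).
\]
The mean is $L/\pi$, and the variance is $\pi^{-2}(\log(2L)+1+\gamma_{\mathrm E})+o(1)$; this is the case $d=1$ of the direct computation \eqref{varball} below. So the left-hand side of \eqref{boot} tends to $2\cG(u)$. Together with \eqref{Dcrude} for bounded $\sigma$, and since $\cG$ grows polynomially, this proves \eqref{Dlimit}.

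\subsubsection*{Real parameters}

Take $s=L^\varepsilon$. The function $\ell(x,\cdot)$ is concave on $\pi_x\Gamma_x$, and its maximum is bounded below. So the set where $\ell(x,\cdot)\le\delta$ has measure $\bigO(\delta)$, and $\int\min\{1,(s\ell)^{-c}\}dp\lesssim s^{-c'}$ for some $c'>0$. Proposition \ref{prop:boundary}, \eqref{Dlimit} and \eqref{channels} now give
\begin{equation}\label{Zbound}
\mathcal Z(\vec u):=\Psi(f_0)-\Psi(f_s)-\sum_j\n(\Lambda_j)\cG(u_j)=\bigO(e^{CU}L^{d-1-c}),\qquad\vec u\in\R^m .
\end{equation}
Since $\cR=\mathcal Z+\Psi(f_s)$, Proposition \ref{prop:smooth} proves the theorem for real $\vec u$.

\subsubsection*{Complex parameters}

The function $\mathcal Z$ is analytic on $\cU$. Integrate the first expression in \eqref{diffid} along the rays $\theta f_0$ and $\theta f_s$, and use Lemma \ref{lem:trace}(b). This shows that $|\mathcal Z|\lesssim L^{d-1}\log L$ on compact subsets of $\cU$.

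Let $\vec u$ lie in such a subset. For a small fixed $\delta>0$, consider $z\mapsto\mathcal Z(\re\vec u+z\im\vec u)$ on the rectangle $|\re z|\le1$, $0\le\im z\le1+\delta$. It is $\bigO(L^{d-1}\log L)$ there, and it is $\bigO(L^{d-1-c})$ on the bottom side by \eqref{Zbound}. The two-constants theorem at $z=i$ gives $\mathcal Z(\vec u)=\bigO(L^{d-1-c'})$ for some $c'>0$. Proposition \ref{prop:smooth} holds for complex $\vec u$, so the proof is complete. \qed

\subsection{Proof of Theorem \ref{thm:ball}}

The mean of $N(\Lambda_j)$ is exactly $\mathfrak m_j$. In the dilated variable, $|P(x,y)|^2=(2\pi)^{-d}J_{d/2}(|x-y|)^2|x-y|^{-d}$, where $J_{d/2}$ is the Bessel function. Hence
\[
\Var N(\Lambda_j)=\int_{L\Lambda_j}\int_{(L\Lambda_j)^c}|P(x,y)|^2\,dy\,dx=\frac{\n(\Lambda_j)}{2\pi}\int_0^\infty LJ_{d/2}(Lt)^2\,\gamma_j(t)\frac{dt}{t}.
\]
The function $\gamma_j$ is bounded, and $\gamma_j(t)=t+\bigO(t^2)$ since the boundary is smooth. Write $\gamma_j(t)=t\one_{t<1}+(\gamma_j(t)-t\one_{t<1})$. For the first part, the Weber--Schafheitlin integral \cite[Section 13.41]{Wat} gives
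\[
\int_0^LJ_{d/2}(t)^2dt=\frac1\pi\Big(\log(2L)-\psi\Big(\frac{d+1}2\Big)\Big)+o(1).
\]
For the second part, we use that $\pi tJ_{d/2}(t)^2$ is bounded and equals $1+\sin(2t-\pi d/2)+\bigO(1/t)$, together with the Riemann--Lebesgue lemma. We obtain
\begin{equation}\label{varball}
\Var N(\Lambda_j)=\sigma_j^2+\frac{1+\gamma_{\mathrm E}}{2\pi^2}\,\n(\Lambda_j)+o(L^{d-1}).
\end{equation}
For $j\ne k$, the covariance is one half of the integral of $|P(x,y)|^2$ against the product of the increments of $\one_{L\Lambda_j}$ and $\one_{L\Lambda_k}$. This product vanishes for $|x-y|<cL$. The same Bessel asymptotics show that the covariance is $\Sigma_{jk}+o(L^{d-1})$. Substituting in \eqref{main} and using \eqref{defG} proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm:entropy}}

Let $\lambda_i$ be the eigenvalues of $T$, and put
\[
\Theta(u)=\log F(u)+\log F(-u)=\sum_i\log\big(1+4\lambda_i(1-\lambda_i)\sinh^2\tfr{u}{2}\big).
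\]
We use the formula of Klich and Levitov \cite{KL}, in the form
\begin{equation}\label{KL}
S(\Lambda)=\int_0^\infty\frac{\Theta(u)\,du}{4\sinh^2(u/2)} .
\end{equation}
To check it for one eigenvalue $\lambda\in(0,1)$, integrate by parts and set $y=e^u$. The integral becomes
\[
\int_1^\infty\Big(\frac1y-\frac{\lambda}{y+(1-\lambda)/\lambda}-\frac{1-\lambda}{y+\lambda/(1-\lambda)}\Big)dy=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda).
\]

By Theorem \ref{thm:main}, $\Theta(u)=u^2\Var N(\Lambda)+2\n(\Lambda)\cG(u)+\cR(u)+\cR(-u)$. Since $\int_0^\infty u^2\,du/(4\sinh^2(u/2))=\pi^2/3$, the first two terms give the main terms of Theorem \ref{thm:entropy}. It remains to bound the contribution of $\cR$ to \eqref{KL}. Let $u_*=4\log\log L$.

The function $\cR$ is analytic for $|u|\le2$ and has a zero of order at least two at $0$. By Theorem \ref{thm:main} and the Schwarz lemma,
\[
|\cR(\pm u)|\lesssim u^2\big(\cN+L^{d-1}e^{-(\log L)^{1/5}}\big),\qquad0\le u\le u_* .
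\]
This range contributes $\bigO(\cN)+o(L^{d-1})$.

For $u>u_*$, we bound $\Theta$ and the two main terms separately. The non-zero numbers $\sqrt{\lambda_i(1-\lambda_i)}$ are the non-zero singular values of $P^\perp\one_{L\Lambda}P$. Using $\log(1+x)\le\sqrt x$ and Lemma \ref{lem:trace}(b), we get $\Theta(u)\lesssim e^{u/2}L^{d-1}\log L$. The same lemma gives $\Var N(\Lambda)\lesssim L^{d-1}\log L$, so the two main terms obey the same bound as $\Theta$. This range therefore contributes $\lesssim e^{-u_*/2}L^{d-1}\log L=o(L^{d-1})$. \qed

\appendix
\section{The half-space model problem}

Write the points of $\R^d$ as $(y,y')\in\R\times\R^{d-1}$. Let $P=\one_\Gamma(-i\nabla)$, where $\Gamma$ is a convex subset of a fixed ball. Let $f(y,y')=h_\theta(y)$ be as in \eqref{model}, with $u$ real and $s\ge1$.

\begin{lemma}\label{lem:decay}
Let $x=(y_0,0)$ with $|y_0|\le s$, and let $v=R_fk_x$. For $r\ge s$,
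\[
\|v\|+\|v\|_\infty\lesssim e^{C|u|},\qquad\|\one_{|(y,y')|>r}\,v\|\lesssim e^{C|u|}(s/r)^{1/4}.
\]
\end{lemma}

\begin{proof}
The first bound holds because $\|R_f\|\le e^{|u|}$ and $\hat v$ is supported in $\Gamma$.

Take the Fourier transform in $y'$, with dual variable $p$. Then $P$ becomes the family $P_p=\one_{I(p)}(-i\partial_y)$, where $I(p)$ is the slice of $\Gamma$ over $p$. The vector $k_x$ becomes $k_p(y)=\frac1{2\pi}\int_{I(p)}e^{i\xi(y-y_0)}d\xi$, and $v$ becomes $v_p=(P_pe^fP_p)^{-1}k_p$. Only $p$ in a bounded set contribute. On $L^2(\R)$, put $\|g\|_*=\|\langle y\rangle^{1/4}g\|$. Since $|k_p(y)|\lesssim\langle y-y_0\rangle^{-1}$, we have $\|k_p\|_*\lesssim s^{1/4}$.

\smallskip
\emph{Normal direction.} Let $I(p)$ have endpoints $\xi_1<\xi_2$, and let $\one_+=\one_{y>0}$. The symbol $e^{u\one_{I(p)}}$ has the Wiener--Hopf factorization $\sigma_+\sigma_-$, where
\[
\sigma_\pm(\xi)=\exp\Big(\frac u2\one_{I(p)}(\xi)\mp\frac{u}{2\pi i}\log\Big|\frac{\xi-\xi_2}{\xi-\xi_1}\Big|\Big).
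\]
The functions $\sigma_+$ and $\sigma_+^{-1}$ extend boundedly and analytically to the lower half-plane, and $\sigma_-$ and $\sigma_-^{-1}$ to the upper one. As Fourier multipliers, the first two preserve $L^2(\R_+)$ and the last two preserve $L^2(\R_-)$. So the operator $\one_+(1+(e^u-1)P_p)\one_+$ on $L^2(\R_+)$ has inverse $\sigma_+^{-1}\one_+\sigma_-^{-1}$. Consequently,
\[
R^{(p)}:=(P_pe^{u\one_+}P_p)^{-1}=P_p-(e^u-1)\,P_p\,\sigma_+^{-1}\one_+\sigma_-^{-1}\one_+P_p .
\]
Each multiplier here is a product of two translates of multipliers of the form $c_\pm|\xi|^{i\alpha}$ on $\pm\xi>0$, with $|\alpha|\le|u|$ and $|c_\pm|\le e^{|u|}$. These are Calder\'on--Zygmund operators. Since $\langle y\rangle^{1/2}$ is an $A_2$ weight, they are bounded for $\|\cdot\|_*$, with norm $\lesssim e^{C|u|}$ \cite[Chapter 7]{Du}. Translating a multiplier does not change this norm, so the bound is uniform in $p$.

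Now $v_p=R^{(p)}\big(k_p-(e^f-e^{u\one_+})v_p\big)$, and $e^f-e^{u\one_+}$ is supported in $[-s,s]$. Therefore
\begin{equation}\label{normal}
\|v_p\|_*\lesssim e^{C|u|}s^{1/4},
\end{equation}
uniformly in $p$. This gives the required bound on the region $|y|>r/2$.

\smallskip
\emph{Tangential directions.} The operator $W_p=P_p^\perp+P_pe^fP_p$ satisfies $W_pv_p=k_p$ and $\|W_p^{-1}\|\le e^{|u|}$. For another momentum $p'$,
\[
W_{p'}(v_{p'}-v_p)=k_{p'}-k_p-(P_{p'}-P_p)(e^f-1)v_p-P_{p'}e^f(P_{p'}-P_p)v_p .
\]
By H\"older's inequality and the Sobolev embedding $H^{1/4}(\R)\subset L^4(\R)$ on the Fourier side, $\|(P_{p'}-P_p)g\|\lesssim|I(p')\triangle I(p)|^{1/4}\|g\|_*$. With \eqref{normal}, we get
\[
\|v_{p'}-v_p\|\lesssim e^{C|u|}s^{1/4}|I(p')\triangle I(p)|^{1/4}.
\]
By convexity, $\int|I(p+\zeta)\triangle I(p)|\,dp\lesssim|\zeta|$. The formula of Plancherel and the Cauchy--Schwarz inequality then give $\|(e^{i\zeta\cdot y'}-1)v\|^2\lesssim e^{C|u|}(s|\zeta|)^{1/2}$. Averaging over $|\zeta|\le1/r$ gives the required bound on the region $|y'|>r/2$.
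\end{proof}

\end{document}
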